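\documentclass[reqno]{amsart}
\usepackage{enumerate,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\ep{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\phi{\varphi}
\def\Ric{\operatorname{Ric}}

\begin{document}
\title[Nodal solutions for generic negative metrics]{Nodal solutions of the Yamabe equation for generic negative metrics in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension $3$ or $4$. We prove that, for a generic metric whose Yamabe operator $L_g$ has a negative first eigenvalue, the equation $L_gu=|u|^{N-2}u$ has infinitely many nodal solutions. No assumption is made on the mass of the Green function, on the second eigenvalue or on the topology. In particular, the conclusion holds for a generic metric on any such manifold which has no metric of positive scalar curvature.
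\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$. We write
$$L_g=c_n\Delta_g+S_g,\qquad c_n=\frac{4(n-1)}{n-2},$$
for its \emph{Yamabe operator}, where $\Delta_g\geq0$ is the Laplacian and $S_g$ is the scalar curvature. The signs of the eigenvalues $\la_1(g)<\la_2(g)\leq\cdots$ of $L_g$ depend only on the conformal class. Ammann and Humbert \cite{AH} and El Sayed \cite{ES} studied what these signs say about \emph{nodal}, that is sign-changing, solutions of
$$L_gu=\ep|u|^{N-2}u,\qquad N=\frac{2n}{n-2},\quad \ep\in\{-1,0,1\}.$$

Suppose that $\la_1(g)<0$, or equivalently that the Yamabe invariant of the conformal class is negative. If $\la_2(g)\leq0$, El Sayed finds a nodal solution with $\ep=\operatorname{sign}\la_2(g)$ without further assumptions. The difficult case is
\begin{equation}\label{Y}
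L_gu=|u|^{N-2}u .
\end{equation}
Testing against a first eigenfunction shows that every nonzero solution of \eqref{Y} is nodal. The problem is therefore to find a nonzero solution. For $\la_2(g)>0$, this is done in \cite{ES} when $n\geq6$ and $g$ is not locally conformally flat.

In low dimensions the minimization used in \cite{ES} depends on the sign of the mass of the Green function. There is no positive mass theorem when $\la_1(g)<0$, and the mass is negative everywhere for a nonempty open set of metrics.

In this paper we treat the dimensions $3$ and $4$ by a method which does not involve the mass. Our main result, Theorem \ref{main}, says that \eqref{Y} has infinitely many nodal solutions for a generic metric with $\la_1(g)<0$. The solutions are sums of positive bubbles over a small background. Their number and positions are selected by a min-max argument.

Section \ref{sec:nodal} discusses earlier work and states the results. Sections \ref{sec:red} and \ref{sec:energy} contain estimates which are uniform in the number of bubbles. The solutions are found in Sections \ref{sec:minmax} and \ref{sec:exist}. Section \ref{sec:gen} contains the transversality arguments.

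\section{Nodal solutions of the Yamabe equation}\label{sec:nodal}

\subsection{Earlier results}
For $\la_1(g)\geq0$, Ammann and Humbert \cite{AH} obtained nodal solutions in high dimensions by minimizing $\la_2\operatorname{vol}^{2/n}$ in a conformal class. Premoselli and V\'etois \cite{PV} showed that this infimum is not attained near the round sphere when $n\leq10$.

For $\la_1(g)<0$, the closest results are those of El Sayed \cite{ES} and their extension by Humbert, Petrides and Premoselli \cite{HPP}, who minimize the first positive eigenvalue. It is proved in \cite{HPP} that \eqref{Y} has a nodal solution in each of the following cases:
\begin{itemize}
\item $\ker L_g=0$, $n\geq6$ and $g$ is not locally conformally flat;
\item $n\geq9$ and $g$ is not locally conformally flat;
\item $\ker L_g=0$, either $n\leq5$ or $g$ is locally conformally flat, and the mass of the Green function is positive at some point.
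\end{itemize}
The mass plays the same role for the non-coercive Brezis--Nirenberg problem in dimension $3$, see \cite{CP}. The last condition is not generic. Indeed, the Green function contains the term $\phi_1\otimes\phi_1/\la_1$, where $\phi_1>0$ is the normalized first eigenfunction. Near a metric with $\la_1=0$, this term makes the mass negative everywhere as soon as $\la_1<0$.

\subsection{The main result}
We give the set of smooth metrics the $C^\infty$ topology, and we denote by $\mathcal M^-$ the open subset where $\la_1<0$. A solution $u$ of \eqref{Y} is \emph{nondegenerate} if $L_g-(N-1)|u|^{N-2}$ is invertible.

\begin{thm}\label{main}
Let $M$ be a closed connected manifold of dimension $3$ or $4$. For every $R>0$, the metrics for which \eqref{Y} has a nondegenerate nodal solution with $\max u>R$ form an open and dense subset of $\mathcal M^-$. Consequently, for all $g$ in a residual subset of $\mathcal M^-$, equation \eqref{Y} has infinitely many smooth nodal solutions.
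\end{thm}

Thus the conclusion of El Sayed's theorem holds in dimensions $3$ and $4$ for an open and dense set of metrics in $\mathcal M^-$. If $M$ has no metric of positive scalar curvature, then $\mathcal M^-$ is dense in the set of all metrics, by Proposition \ref{generic}(i) below. This gives:

\begin{cor}
Let $M$ be a closed connected manifold of dimension $3$ or $4$ with no metric of positive scalar curvature, for instance a torus, a hyperbolic manifold or the $K3$ surface. For a generic metric on $M$, equation \eqref{Y} has infinitely many nodal solutions.
\end{cor}

We expect solutions to exist for every metric in $\mathcal M^-$, but we do not prove this. In particular, the theorem says nothing about a hyperbolic metric itself, and our argument does not cover $n=5$.

From now on $n\in\{3,4\}$. Let $\mathcal C_g$ be the Cotton tensor if $n=3$ and the Bach tensor if $n=4$. We write $^\circ$ for the traceless part of a symmetric tensor. We will meet the following overdetermined system for a metric $\hat g$ and two functions $f,\psi$:
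\begin{equation}\label{over}
\begin{gathered}
S_{\hat g}=4n(n-1),\qquad \Delta f=4nf,\qquad \Delta\psi=4n\psi+4nNf^2-2|df|^2,\\
\big(\nabla^2\psi-\psi\Ric-c_n\,df\otimes df\big)^\circ=0,\qquad \psi\neq0 .
\end{gathered}
\end{equation}
Theorem \ref{main} follows from three propositions.

\begin{prop}\label{generic}
There is an open and dense set $\mathcal O$ of metrics such that, for $g\in\mathcal O$:
\begin{enumerate}[(i)]
\item $\ker L_g=0$;
\item $\mathcal C_g$ vanishes nowhere;
\item there is no nonempty open set on which \eqref{over} has a solution with $\hat g$ conformal to $g$.
\end{enumerate}
\end{prop}

\begin{prop}\label{exist}
Let $g_0\in\mathcal O\cap\mathcal M^-$ and $R>0$. Every neighborhood of $g_0$ contains a metric for which \eqref{Y} has a solution with $\max u>R$.
\end{prop}

\begin{prop}\label{nondeg}
Let $g\in\mathcal O$ and let $u\not\equiv0$ solve \eqref{Y}. There are pairs $(g',u')$ arbitrarily close to $(g,u)$ such that $u'$ is a nondegenerate solution for $g'$.
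\end{prop}

Indeed, these propositions give the density in Theorem \ref{main}. Openness follows from the implicit function theorem, and the last assertion follows by intersecting over $R\in\mathbb N$.

\subsection{Outline of the construction}
The main work is the proof of Proposition \ref{exist}. Bubbles with small weights $t_j$ at points $\xi_j$ have an interaction energy proportional to $-\sum_{i\neq j}t_it_j\Gamma(\xi_i,\xi_j)$, where $\Gamma$ is the Green function. This energy is negative when many bubbles lie on one curve. Because $\la_1<0$, it is positive when the bubbles are spread over $M$ like the first eigenfunction.

We pass from the first situation to the second by adding curves of bubbles one at a time. Each curve raises a min-max value by an arbitrarily small amount, so one of these values is small and positive. It remains to keep the corresponding critical point inside the region where the bubble approximation is valid. For this purpose the metric is also treated as a variable.

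Several ingredients come from earlier work. The use of configurations of many bubbles to detect solutions goes back to Bahri and Coron \cite{BC}. Chains of bubbles over a background of the opposite sign were constructed on the sphere by del Pino, Musso, Pacard and Pistoia \cite{dPMPP}. A Coulomb energy for an operator of index one is used by Chu and Stern \cite{CS} to double minimal surfaces. The binary tree configurations of Section \ref{sec:minmax} come from Gromov's proof of the waist inequality \cite{Gr}, see also \cite{KV}. Varying the metric in a min-max problem to obtain a generic result is in the spirit of Irie, Marques and Neves \cite{IMN}, and the count of jets in Section \ref{sec:gen} is in the spirit of \cite{BCS}.

\section{Sums of bubbles}\label{sec:red}

\subsection{Notation}
Fix $g_0\in\mathcal O\cap\mathcal M^-$, a large integer $s$ and a small $\eta_0>0$. Let $\cG$ be the set of smooth metrics with $\|g-g_0\|_{H^s}<2\eta_0$. We may assume that $\cG$ lies in the prescribed neighborhood of $g_0$, and that $\la_1<0$, (i) and (ii) hold uniformly on $\cG$. The constants $c,C>0$ and the symbol $O$ are uniform on $\cG$. \emph{They depend neither on the small parameter $\de$ below nor on the number of bubbles.}

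Put $p=N-1\in\{5,3\}$, $\theta=1/(n-2)$ and $P=P_g=L_g/(4n(n-1))$. Up to a constant factor, solutions of \eqref{Y} are solutions of $Pu=u^p$, that is, critical points of
$$J_g(u)=\int_M\Big(\frac12uPu-\frac1Nu^N\Big)dv_g .$$
On $\R^n$ let $P_0=\Delta/(n(n-2))$ and
$$U=U_\mu=\Big(\frac{\mu}{\mu^2+|x|^2}\Big)^{\frac{n-2}2}.$$
We call $t=\mu^{(n-2)/2}$ the \emph{weight} of this bubble. We have $P_0U=U^p$ and $\int U^p=\kappa t$, where $\kappa=\operatorname{vol}(S^{n-1})/n$. The kernel of $P_0^{-1}$ is $\kappa^{-1}|x-y|^{2-n}$. Set
$$E=\frac1n\int U^N,\qquad Z_0=t\partial_tU,\qquad Z_l=-\mu\,\partial_lU\quad(1\leq l\leq n).$$
The functions $Z_0,\dots,Z_n$ span the kernel of $P_0-pU^{p-1}$ in $D^{1,2}(\R^n)$, see \cite{BE}.

We use conformal normal coordinates \cite[Theorem 5.1]{LP}. Near each $\xi\in M$ there is a function $\Lambda_\xi>0$, with $\Lambda_\xi(\xi)=1$, such that $g_\xi=\Lambda_\xi^{N-2}g$ satisfies $\det g_\xi=1+O(|x|^5)$ and $S_{g_\xi}=O(|x|^2)$ in its normal coordinates $x$ at $\xi$. We take $\Lambda_\xi$ polynomial in the normal coordinates of $g$, with coefficients depending smoothly on a finite jet of $g$ at $\xi$. For radial functions,
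\begin{equation}\label{radial}
P_{g_\xi}w=P_0w+O\big(|x|^2|w|+|x|^4|w'|\big).
\end{equation}
Let $\kappa^{-1}\Gamma$ be the kernel of $P^{-1}$ and $d$ the distance. Then
\begin{equation}\label{green}
\begin{gathered}
|\Gamma-d^{2-n}|\leq Cd^{3-n},\qquad|\nabla\Gamma|\leq Cd^{1-n},\\
\Gamma(\xi,x)=\Lambda_\xi(x)\big(|x|^{2-n}+O(1)\big).
\end{gathered}
\end{equation}
The last formula follows from \eqref{radial}, since $n\leq4$. Fix a smooth symmetric function $K$ off the diagonal of $M\times M$, independent of $g$, with $cd^{2-n}\leq K\leq Cd^{2-n}$. Then $\Gamma\geq cK-C$.

A configuration $z=(\xi_j,t_j)_{1\leq j\leq k}$ of distinct points and positive weights is \emph{admissible} if
$$T:=\sum_jt_j<\de\qquad\text{and}\qquad q_j:=\sum_{i\neq j}t_iK(\xi_i,\xi_j)<\de\quad\text{for all }j .$$
Let $\mu_j=t_j^{2\theta}$ and $r_j=r_0(t_j/\de)^\theta$. Let $B_j$ be the ball $\{|x|<r_j\}$ in the coordinates at $\xi_j$. Since $t_j\leq C\de\,d(\xi_i,\xi_j)^{n-2}$ for $i\neq j$, we can fix $r_0$ so small that the balls $4B_j$ are disjoint. We set
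$$\ep_j=\frac{\mu_j}{r_j}=\frac{(t_j\de)^\theta}{r_0}\leq C\de^{2\theta},\qquad\omega_j=\Big(\frac{\mu_j+|x|}{r_j}\Big)^{1/2}.$$
Let $\chi\geq0$ be a radial cut-off function, equal to $1$ for $|x|\leq\frac12$ and to $0$ for $|x|\geq1$. Define
$$W_j=\chi(x/r_j)\,\Lambda_{\xi_j}U_{\mu_j},\qquad W=\sum_jW_j .$$
On $\R^n$ let $\zeta_\mu=\mu^{-2}t\,\chi(x/\mu)(Z_0,\dots,Z_n)$. This function has size $\mu^{-2}$, and
$$\int\zeta_{\mu,l}Z_{l'}\,dx=t\,\alpha_l\,\de_{ll'}$$
with constants $\alpha_l>0$. Define $\zeta_j$ on $M$ by $\zeta_j\,dv_g=\zeta_{\mu_j}\,dx$. We look for $u=W+\phi$ and $a_j\in\R^{n+1}$ such that
\begin{equation}\label{red}
Pu-u^p=\sum_ja_j\cdot\zeta_j,\qquad\int_M\phi\,\zeta_j\,dv_g=0\quad\text{for all }j .
\end{equation}

\subsection{The reduced energy}

\begin{prop}\label{reduction}
There is $C_1$ such that, for small $\de$, every $g\in\cG$ and every admissible $z$, problem \eqref{red} has a unique solution with $\|\phi\|_\infty\leq C_1\de$. It depends smoothly on $(g,z)$. The function $F=F_g(z)=J_g(u)-kE$ has the following properties.
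\begin{enumerate}[(a)]
\item $|a_j|\leq C\de$, and $|\phi|\leq C(|a_j|+\de\omega_j+\de^{1+\theta})$ on $B_j$.
\item $\big(\partial_{t_j}F,\ \mu_jt_j^{-1}\partial_{\xi_j}F\big)=(\alpha_la_{j,l})_{0\leq l\leq n}+O(\de|a_j|)$.
\item $\partial_{t_j}F=-\kappa\sum_{i\neq j}t_i\Gamma(\xi_i,\xi_j)+O(t_j+\de^{1+\theta})$.
\item $\partial_gF[h]=\partial_gJ_g(u)[h]+O\big(\|h\|_{H^s}\sum_jt_j|a_j|\big)$. The error is zero if $h$ vanishes on all the balls $\{|x|<2\mu_j\}$.
\item Consider a sequence with $k$ fixed in which the metrics converge in $\cG$, some weights tend to $0$, and the other bubbles converge to an admissible configuration $z'$. Then $F$ and the multipliers $a_j$ of the remaining bubbles converge to those of $z'$. If $z'$ is empty, then $F\to0$ and $\partial_gF[h]\to0$ for every $h$.
\end{enumerate}
\end{prop}

Admissibility is preserved when weights are decreased. Integrating (c) along $(\xi,\la t)$, $0<\la\leq1$, and using (e), we get
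\begin{equation}\label{Fexp}
F=-\frac\kappa2\sum_{i\neq j}t_it_j\Gamma(\xi_i,\xi_j)+O\Big(\sum_jt_j^2+\de^{1+\theta}T\Big).
\end{equation}
In particular $|F|\leq C\de^2$. We also deduce from (c) that
\begin{equation}\label{dtF}
\partial_{t_j}F\leq-cq_j+CT+C\de^{1+\theta}.
\end{equation}

\subsection{Proof of Proposition \ref{reduction}}
We drop the index $j$ when working in one ball.

\subsubsection{Summation over the bubbles}
For every $y\in M$,
\begin{equation}\label{sum}
\sum_{i:\,y\notin B_i}t_i\,d(y,\xi_i)^{2-n}\leq C\de .
\end{equation}
Indeed, let $\xi_j$ be a center nearest to $y$. Then $d(\xi_i,\xi_j)\leq2d(y,\xi_i)$, so the terms $i\neq j$ contribute at most $Cq_j$. The term $i=j$, if present, is at most $Ct_jr_j^{2-n}\leq C\de$.

Suppose that $\int_{B_i}d(y,\cdot)^{2-n}|f|\leq\gamma$ for all $i$ and $y$. Then $\int_{B_i}|f|\leq C\gamma r_i^{n-2}\leq C\gamma t_i/\de$, and \eqref{sum} gives
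\begin{equation}\label{kato}
\|P^{-1}(f1_{\cup B_i})\|_\infty\leq C\gamma .
\end{equation}
Since $U^{p-1}=\mu^2(\mu^2+|x|^2)^{-2}$, we have on $\R^n$
\begin{equation}\label{ints}
P_0^{-1}(U^{p-1})\leq C\Big(\frac\mu{\mu+|x|}\Big)^{1/2}=\frac{C\ep^{1/2}}{\omega},\qquad P_0^{-1}(U^{p-1}\omega)\leq C\ep^{1/2}.
\end{equation}
Recall that $\ep^{1/2}\leq C\de^\theta$. The first estimate, evaluated at $|x|=2r$, gives $\int_{B_j}U^{p-1}\leq C\de^{\theta-1}t_j$.

\subsubsection{The linear problem}
Given $w\in L^\infty(\R^n)$ and $v\in\R^{n+1}$, consider
\begin{equation}\label{model}
\phi=w+P_0^{-1}(pU^{p-1}\phi+a\cdot\zeta_\mu),\qquad\mu^{2-n}\int\phi\,\zeta_\mu=v .
\end{equation}
This is a scale invariant Fredholm problem of index zero on $L^\infty\times\R^{n+1}$. Pairing the first equation with $pU^{p-1}Z_l$ gives
$$t\alpha_la_l=-\int pU^{p-1}Z_lw .$$
If $w=0$ and $v=0$, then $a=0$ and, by bootstrapping, $\phi\in D^{1,2}$. So $\phi$ is a combination of the $Z_l$, and it vanishes by the constraint. Hence \eqref{model} is uniquely solvable, with $\|\phi\|_\infty+|a|\leq C(\|w\|_\infty+|v|)$. For $w=1$ we find $a=(-\kappa/\alpha_0,0,\dots,0)$.

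Let $V=pW^{p-1}$. For $\phi\in C^0(M)$ and multipliers $(a_i)$, write $\|(\phi,a)\|=\|\phi\|_\infty+\max|a_i|$. We claim that, on $B_j$,
\begin{equation}\label{loc}
P^{-1}\Big(V\phi+\sum_ia_i\cdot\zeta_i\Big)=P_0^{-1}\big(pU^{p-1}\phi1_{B_j}+a_j\cdot\zeta_{\mu_j}\big)+O\big(\de^\theta\|(\phi,a)\|\big).
\end{equation}
Moreover, the left side is $O(\de^\theta\|(\phi,a)\|)$ outside $\bigcup B_i$, and so is the first term on the right outside $B_j$.

Indeed, $|\zeta_\mu|\leq CU^{p-1}$. By \eqref{ints} and \eqref{sum}, the balls which do not contain a given point contribute $O(\de^\theta\|(\phi,a)\|)$ there. Within $B_j$ we have $|W^{p-1}-U^{p-1}|\leq C\omega U^{p-1}$. By \eqref{green}, the kernels of $P^{-1}$ and $P_0^{-1}$, volume elements included, differ by at most $C(\omega(x)+\omega(y))|x-y|^{2-n}$. The claim now follows from \eqref{ints}.

Given $w\in C^0(M)$, consider
\begin{equation}\label{lin}
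\phi=w+P^{-1}\Big(V\phi+\sum_ia_i\cdot\zeta_i\Big),\qquad\int_M\phi\,\zeta_i\,dv_g=0 .
\end{equation}
By \eqref{loc}, the function $\phi1_{B_j}$ solves \eqref{model} with $v=0$ and with data bounded by $\|w\|_\infty+C\de^\theta\|(\phi,a)\|$. The same bound holds for $|\phi|$ outside the balls. For small $\de$ we obtain $\|(\phi,a)\|\leq C\|w\|_\infty$. By the Fredholm alternative, \eqref{lin} is uniquely solvable.

\subsubsection{The nonlinear problem}
Put $e_j=W_j^p-PW_j$, $e=\sum e_j$ and $Q(\phi)=(W+\phi)^p-W^p-V\phi$. Problem \eqref{red} is \eqref{lin} with $w=P^{-1}(e+Q(\phi))$.

By \eqref{radial} and conformal covariance, $|e_j|\leq C\de r_j^{-2}$ on $B_j$, and $e_j=0$ elsewhere. So $\int|e_j|\leq Ct_j$, and \eqref{sum} and \eqref{kato} give
\begin{equation}\label{Pe}
\|P^{-1}e\|_\infty\leq C\de,\qquad|\nabla P^{-1}e|\leq C\de/r_j\quad\text{on }B_j .
\end{equation}
On $B_j$ we have $\de\leq CU\omega$. For $\phi,\phi'$ in the ball of radius $C_1\de$ of $C^0(M)$, it follows that
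\begin{equation}\label{Q}
|Q(\phi)-Q(\phi')|\leq C\Big(\sum_jU_{\mu_j}^{p-1}\omega_j1_{B_j}+\de^{p-1}\Big)|\phi-\phi'| .
\end{equation}
By \eqref{kato} and \eqref{ints}, the map $P^{-1}Q$ is $C\de^\theta$-Lipschitz on this ball. For a suitable $C_1$, the contraction principle gives existence, uniqueness and $|a_j|\leq C\de$. Smooth dependence follows from the implicit function theorem.

\subsubsection{The multipliers}
Let $b_j=P^{-1}e(\xi_j)$. We first show that
\begin{equation}\label{bj}
b_j=\sum_{i\neq j}t_i\Gamma(\xi_i,\xi_j)+O(t_j+\de^{1+\theta}).
\end{equation}
For $i\neq j$ we have $P^{-1}e_i(\xi_j)=P^{-1}(W_i^p)(\xi_j)$. Now $\int W_i^p=\kappa t_i(1+O(\ep_i))$ and $\int|x|W_i^p\leq Ct_i\mu_i$. Hence this term is $t_i\Gamma(\xi_i,\xi_j)+O(\ep_it_id(\xi_i,\xi_j)^{2-n})$, and the errors add up to $O(\de^{1+2\theta})$.

For $i=j$, we have on $B_j$
$$\Lambda_{\xi_j}^{-p}e_j=P_0\big((1-\chi(x/r))\,t|x|^{2-n}\big)+O(\de\ep^2r^{-2}+\de r^2).$$
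The first term is supported in $B_j$. Its integral against $|x|^{2-n}dx$ is zero, because $(1-\chi(x/r))|x|^{2-n}$ vanishes at the origin and at infinity. By \eqref{green}, we get $P^{-1}e_j(\xi_j)=O(t_j+\de\ep^2)$. This proves \eqref{bj}.

Let $\tilde\phi$ be equal to $\phi$ on $B_j$ and to $b_j$ on $\R^n\setminus B_j$. By \eqref{ints}, \eqref{loc} and \eqref{Pe},
$$\tilde\phi=b_j+w_1+O(\de^{1+\theta})+P_0^{-1}(pU^{p-1}\tilde\phi+a_j\cdot\zeta_\mu),\qquad|w_1|\leq C\de\omega1_{B_j}.$$
Using \eqref{ints} again, we see that $\tilde\phi-w_1$ solves \eqref{model} with $w=b_j+O(\de^{1+\theta})$ and $v=O(\de^{1+\theta})$. Therefore
\begin{equation}\label{aj}
a_j=(-\kappa b_j/\alpha_0,0,\dots,0)+O(\de^{1+\theta}),
\end{equation}
and $|\tilde\phi-w_1|\leq C(|b_j|+\de^{1+\theta})$. This gives (a).

\subsubsection{The derivatives of $F$}
Denote by a dot the derivative with respect to any parameter. Differentiating the constraints in \eqref{red}, we get
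$$J_g'(u)\dot u=\sum_ja_j\cdot\Big(\int\dot W_j\,\zeta_j\,dv_g-\int\phi\,(\zeta_j\,dv_g)^{\displaystyle\cdot}\Big).$$
The $j$-th bracket involves only the variations of $\xi_j$, of $t_j$, and of the metric on $\{|x|<2\mu_j\}$.

For the derivatives $t_j\partial_{t_j}$ and $\mu_j\partial_{\xi_j}$, we have $\dot W_j=Z_l+O(\mu U)$ on the support of $\zeta_j$. The second integral is $O(\de\mu^{n-2})=O(\de t^2)$. Since $\mu\leq\de$, this proves (b). Then (c) follows from \eqref{bj} and \eqref{aj}. For a variation $h$ of the metric, the bracket is $O(t_j\|h\|_{H^s})$, which proves (d).

\subsubsection{Vanishing weights}
Consider a sequence as in (e). We have $P\phi=e+Q(\phi)+V\phi+\sum a_j\cdot\zeta_j$. This function tends to $0$ in $L^1$ on the shrinking balls and is uniformly bounded elsewhere. Along a subsequence the multipliers converge and $\phi$ converges almost everywhere, so $P\phi$ converges in $L^1$. The limit solves \eqref{red} for $z'$, and uniqueness identifies it.

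Since $\phi$ is uniformly bounded, $\int\phi P\phi$ converges as well. So $\phi$ converges in $H^1$. Each disappearing $W_j$ is supported in a shrinking ball, tends weakly to $0$ in $H^1$, and satisfies $J_g(W_j)\to E$. Hence $F$ converges to $F(z')$.

If $z'$ is empty, then $\phi\to0$ in $H^1$. By (d), it remains to see that $\partial_gJ_g(W_j)[h]\to0$. After rescaling, the limit is the derivative of the energy of $U$ under a constant variation of the Euclidean metric. Such a variation is induced by linear changes of coordinates, and $U$ is a critical point, so the limit is zero. \hfill$\square$

\section{Stationary configurations}\label{sec:energy}

We call an admissible configuration \emph{stationary} if $\partial_{\xi_j}F=0$ and $\partial_{t_j}F\geq0$ for all $j$. We call a bubble \emph{heavy} if $t_j>\de|\log\de|^{-2}$. The two propositions of this section treat the cases without and with a heavy bubble.

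\begin{prop}\label{lower}
For small $\de$, every stationary configuration satisfies
$$F\geq\frac13\sum_jt_j\partial_{t_j}F-C\de^N|\log\de| .$$
Let $A\geq1$ and let $\de$ be small depending on $A$. If moreover $T\geq\de/(2A)$ and no bubble is heavy, then
$$F\geq\frac13\sum_jt_j\partial_{t_j}F+c\,(\de/A)^N .$$
\end{prop}

\begin{prop}\label{stress}
There is $b>0$ with the following property. For each small $\de$ there is a finite-dimensional space $H_\de$ of smooth symmetric $2$-tensors such that, for every $g\in\cG$ and every admissible configuration with a heavy bubble, some $h\in H_\de$ satisfies
$$\|h\|_{H^s}\leq1\qquad\text{and}\qquad\partial_gF[h]\geq\de^2|\log\de|^{-b}.$$
\end{prop}

\subsection{Proof of Proposition \ref{lower}}
By Proposition \ref{reduction}(b), we have $|a_j|\leq C\partial_{t_j}F$. Testing \eqref{red} against $u$ gives
\begin{equation}\label{Jid}
J_g(u)=\frac1n\int_Mu^N\,dv_g+\frac12\sum_ja_j\cdot\int\Lambda_{\xi_j}\zeta_{\mu_j}U_{\mu_j}\,dx .
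\end{equation}
Work in one ball $B'=\frac12B_j$ with the metric $g_\xi$, and write $u/\Lambda_\xi=U+\psi$. We have $|\psi|\leq C\de\leq CU$ on $B'$. By convexity, and since $N/n=(p-1)/2$,
\begin{equation}\label{convex}
\frac1n\int_{B'}u^N\,dv_g\geq E+\frac{p-1}2\int_{B'}U^p\psi\,dv_{g_\xi}-C\ep^n .
\end{equation}
To compute the linear term we use the function
$$Y=U-Z_0=\frac{2\mu^2U}{\mu^2+|x|^2},\qquad(P_0-pU^{p-1})Y=-(p-1)U^p .$$
It decays like $\mu^2t|x|^{-n}$, which is faster than $U$. By \eqref{radial}, the equation for $\psi$ reads
$$\Big((P_{g_\xi}-pU^{p-1})\psi+O(|x|^2U+U^{p-2}\psi^2)\Big)dv_{g_\xi}=\Lambda_\xi\,a\cdot\zeta_\mu\,dx .$$
We test it against $\chi(2x/r)Y$ and integrate by parts. The cut-off and the difference $P_{g_\xi}-P_0$, acting on the test function, produce an error $O(\de t\ep^2)=O(\ep^n)$. Next,
$$\int_{B'}|x|^2UY\leq Ct^N|\log\ep| .$$
We also have $\int YU^{p-2}\leq Ct^2$ and $\int YU^{p-2}\omega^2\leq Ct^2\ep$. By Proposition \ref{reduction}(a),
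$$\int_{B'}YU^{p-2}\psi^2\leq Ct^2\big(|a|^2+\de^{2+2\theta}\big).$$
Since $t<\de$ and $n\in\{3,4\}$, each of $\ep^n$, $t^N|\log\ep|$ and $t^2\de^{2+2\theta}$ is at most $Ct^2\de^{N-2}|\log\de|$. We conclude that
$$(p-1)\int_{B'}U^p\psi\,dv_{g_\xi}=-a\cdot\int\Lambda_\xi\zeta_\mu Y\,dx+O\big(t^2|a|^2+t^2\de^{N-2}|\log\de|\big).$$
Insert this into \eqref{convex} and \eqref{Jid}. The terms which are linear in $a$ combine to
$$\frac12\,a\cdot\int\Lambda_\xi\zeta_\mu Z_0\,dx=\frac12\,t\,\partial_tF+O(\de t|a|).$$
Let $\Omega=M\setminus\bigcup\frac12B_j$. Summing over $j$, we obtain for small $\de$
\begin{equation}\label{key}
F\geq\frac13\sum_jt_j\partial_{t_j}F+\frac1n\int_\Omega u^N\,dv_g-C\de^{N-2}|\log\de|\sum_jt_j^2 .
\end{equation}
This gives the first assertion.

Assume now that no bubble is heavy and that $T\geq\de/(2A)$. The last term of \eqref{key} is then $O(\de^N/|\log\de|)$. Integrating \eqref{red} over $M$ and using \eqref{Q}, we get
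$$\int_Mu\,P1\,dv_g=\kappa T+O(\de^\theta T+\de^p).$$
Thus $\int_M|u|\geq cT$. On the other hand $\int_{B_j}|u|\leq Ct_jr_j^2$, and $\max r_j\to0$ as $\de\to0$. Hence $\int_\Omega|u|\geq cT$. By H\"older's inequality $\int_\Omega u^N\geq cT^N$, and the second assertion follows from \eqref{key}. \hfill$\square$

\subsection{Proof of Proposition \ref{stress}}
Let the $j$-th bubble be heavy, so that $r_j\geq r_0|\log\de|^{-2}$. Put $\rho=c_1r_j$, where the constant $c_1$ is so small that $W_j\geq2C_1\de$ for $|x|\leq4\rho$. Let $D$ be a geodesic ball of radius $\rho$ centered at a point with $|x|=2\rho$. It avoids all the balls $\{|x|<2\mu_i\}$. On $D$ we have $c\leq u/\de\leq C$ and $Pu=u^p$.

Therefore $\hat g=\rho^{-2}(u/\de)^{N-2}g$ has constant scalar curvature on $D$. In coordinates rescaled by $\rho$, it is uniformly positive, and it is uniformly bounded in $C^6$ on $\frac12D$ by elliptic estimates. By conformal covariance and Proposition \ref{generic}(ii), $|\mathcal C_{\hat g}|_{\hat g}\geq c\rho^4$.

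The scalar curvature being constant, the Cotton tensor is linear in $\nabla\Ric^\circ$. The Bach tensor is the sum of a term linear in $\nabla^2\Ric^\circ$ and of a contraction of $\Ric^\circ$ with the Weyl tensor. So, in the rescaled coordinates on $\frac14D$,
$$c\rho^4\leq\|\Ric^\circ_{\hat g}\|_{C^2}\leq C\|\Ric^\circ_{\hat g}\|_{C^0}^{1/2},$$
by interpolation with the $C^4$ bound. Hence there is a ball of rescaled radius $c\rho^8$ on which $\Ric^\circ_{\hat g}$ is close, in relative terms, to a constant tensor of norm at least $c\rho^8$.

For a traceless $h$ supported in $\frac12D$, Proposition \ref{reduction}(d) and the first variation of the total scalar curvature of $u^{N-2}g$ give
$$\partial_gF[h]=\partial_gJ_g(u)[h]=-\frac1{8n(n-1)}\int_Du^2\langle\Ric^\circ_{\hat g},h\rangle_g\,dv_g .$$
Take for $h$ a negative multiple of the traceless part of the constant tensor above, times a bump function on the small ball, normalized by $\|h\|_{H^s}=1$. Then $\partial_gF[h]\geq c\de^2\rho^{b'}$, with $b'$ depending only on $s$. For $b=2b'+1$ and small $\de$, this is at least $2\de^2|\log\de|^{-b}$.

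For fixed $\de$, the data $(g,D,u|_{\frac34D})$ range over a set which is totally bounded in the $C^2$ topology. The expression $\partial_gJ_g(u)[h]$ is uniformly continuous in these data. So finitely many of the tensors $h$ suffice, at the cost of the factor $2$. We let $H_\de$ be their span. \hfill$\square$

\section{A min-max argument}\label{sec:minmax}

\subsection{The penalized energy}
Let $A$ be a large constant, to be fixed independently of $\de$. Then take $\de$ small and put
$$\sigma=\de^{N+1},\qquad\mathcal B=\{h\in H_\de:\|h\|_{H^s}\leq\eta_0\}.$$
Choose a smooth function $\Xi\geq0$ on $[0,\de)$ which vanishes on $[0,\de/2]$, tends to $+\infty$ at $\de$, and satisfies $y\,\Xi'(y)\geq3\Xi(y)$.

We now allow zero weights. The bubbles with positive weight are called \emph{active}, and the others are ignored. For $(h,z)\in\mathcal B\times(M\times[0,\de])^k$, set
$$\cF(h,z)=F_{g_0+h}(z)+\de^3\|h\|_{H^s}^2-\Xi(AT)-\sum_{j\text{ active}}\Xi(q_j)$$
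if $AT<\de$ and $q_j<\de$ for all active $j$. Set $\cF=-\infty$ otherwise, in particular if two active bubbles have the same center.

The function $\cF$ is upper semicontinuous. This follows from Proposition \ref{reduction}(e) and the bound $|F|\leq C\de^2$, since deleting a bubble can only decrease the penalties. For $\underline t>0$, it is smooth where it is finite on
$$X(k,\underline t)=\mathcal B\times(M\times[\underline t,\de])^k .$$
A \emph{critical point} on this manifold with corners is a point where $\cF$ is finite and has nonnegative derivative in every direction of the tangent cone.

\begin{prop}\label{crit}
There are an integer $k\geq1$ and a sequence $\underline t\to0$ such that $\cF$ has a critical point on each $X(k,\underline t)$ with value in $[\sigma/2,3\sigma]$.
\end{prop}

The rest of this section is the proof of this proposition.

\subsection{Bubbles on a curve}
By the multijet transversality theorem \cite{GG}, there is a smooth map $\pi:M\to\R^{n-1}$ with the following two properties. First, for every $m$, let
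$$Y_m=\{\xi\in M^m:\pi(\xi_1)=\dots=\pi(\xi_m)\}.$$
The subset $Y_m^\circ$ of tuples of distinct points is cut out transversally, so it is a manifold of dimension $m+n-1$. Second, every fiber of $\pi$ contains fewer than $n$ critical points. Indeed, the condition that $n$ distinct points be critical and have the same image has codimension $2n+(n-1)^2>n^2$.

Each fiber is thus the union of a finite set and of countably many arcs, so it has zero capacity for the kernel $K$. It follows that
$$A_m:=\inf_{\xi\in Y_m}\frac1{m^2}\sum_{j\neq j'}K(\xi_j,\xi_{j'})\longrightarrow+\infty .$$
Otherwise, a limit of empirical measures would be a probability measure of finite energy supported in a fiber.

\begin{lem}\label{add}
If $m$ is large, adding to any configuration $m$ bubbles with centers $\xi\in Y_m$ and equal weights increases $\cF$ by at most $\sigma$.
\end{lem}

\begin{proof}
Let $\tau$ be the total weight of the new bubbles. We may assume that the new value of $\cF$ is finite, and then it is finite for all smaller $\tau$. The average of $q_j$ over the new bubbles is at least $A_m\tau$. By \eqref{dtF}, we have $\partial_\tau F\leq C\de-cA_m\tau$. Using Proposition \ref{reduction}(e) at $\tau=0$, we see that $F$ increases by at most $C\de^2/A_m$. The penalties can only increase.
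\end{proof}

We fix such an $m$ of the form $2^L$. Consider configurations of $\ell$ groups of $m$ bubbles, and let
$$X_\ell=\mathcal B\times(M\times[0,\de])^{m\ell},\qquad Q_\ell=(Y_m\times[0,\de])^\ell .$$
The group $(\mathfrak S_m)^\ell$ acts on both spaces by permutations inside the groups. We consider the continuous equivariant maps $\Phi:Q_\ell\to X_\ell$ which satisfy the following conditions at each point $(\xi^i,\tau_i)_{1\leq i\leq\ell}$:
\begin{equation}\label{bc}
\begin{aligned}
\tau_i=0&\ \Longrightarrow\ \text{all the weights of the $i$-th group vanish},\\
\tau_i=\de&\ \Longrightarrow\ T\geq\de .
\end{aligned}
\end{equation}
The standard example $\Phi_0$ has $h=0$, and its $i$-th group has centers $\xi^i$ and weights $\tau_i/m$. Let $\mathcal H_\ell$ be the class of maps which are homotopic to $\Phi_0$ through such maps, and set
$$\gamma_\ell=\inf_{\Phi\in\mathcal H_\ell}\ \max_{Q_\ell}\ \cF\circ\Phi .$$
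We have $\gamma_0=0$. Adding one standard group to a map of $\mathcal H_\ell$ gives a map of $\mathcal H_{\ell+1}$. By Lemma \ref{add},
\begin{equation}\label{step}
\gamma_{\ell+1}\leq\gamma_\ell+\sigma .
\end{equation}

\subsection{Bubbles spread over the manifold}

\begin{lem}\label{large}
For large $\ell$ we have $\gamma_\ell>\sigma$.
\end{lem}

\begin{proof}
We construct a subset of $X_\ell$ which is met by every map of $\mathcal H_\ell$ and on which $\cF$ is large.

\emph{A cycle of configurations.} Choose a unit vector $e_v\in\R^n$ for each of the $m-1$ words $v$ of length less than $L$ in the letters $\pm1$. They define $m$ points
$$x_w=\sum_{l=1}^L4^{-l}w_l\,e_{w_1\cdots w_{l-1}},\qquad w\in\{\pm1\}^L .$$
At each node of this binary tree, the distance between the two subclusters exceeds their diameters. So the unordered set $\{x_w\}$ determines the tree. It also determines each $e_v$, up to exchanging two subclusters, as a multiple of the difference of their barycenters. These unordered sets therefore form a closed submanifold $\mathcal Z$, of dimension $(n-1)(m-1)$, of the space of $m$-point subsets of $\R^n$. It is invariant under $O(n)$. For $y\in M$ and small $\rho>0$, let $\mathcal Z(y,\rho)=\exp_y(\rho\mathcal Z)$, using the metric $g_0$.

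The mod $2$ intersection number of $\mathcal Z(y,\rho)$ with $Y_m^\circ/\mathfrak S_m$, in the space of $m$-point subsets of $M$, is $1$. Indeed, it does not depend on $(y,\rho)$. Take a regular point $y$ of $\pi$ and let $\rho\to0$. After rescaling, $\pi$ converges in $C^1$ to a linear surjection $\pi_0$. Taking differences of barycenters, the equations for $Y_m$ become $\pi_0(e_v)=0$ for all $v$. Their solutions are nondegenerate, and they all give the same unordered set.

\emph{The dual set.} Let $\nu$ be the probability measure proportional to $\phi_1\,dv_{g_0}$, where $\phi_1>0$ is a first eigenfunction of $P_{g_0}$. Since $\la_1(g_0)<0$, we may assume, by the choice of $\eta_0$, that
\begin{equation}\label{neg}
\iint\Gamma\,d\nu\,d\nu\leq-\beta<0\qquad\text{for all }g\in\cG .
\end{equation}
For each $\ell$, choose points $y_1,\dots,y_\ell$ at mutual distances at least $c\,\ell^{-1/n}$, whose empirical measures converge to $\nu$. Let $\rho=c\,\ell^{-1/n}/10$ and $T_*=\de/(2A)$. Let $\mathcal D\subset X_\ell$ be the set where, for each $i$, the centers of the $i$-th group form an element of $\mathcal Z(y_i,\rho)$ and its weights add up to $T_*/\ell$.

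On $\mathcal D$, the contribution to $q_j$ of the group of the $j$-th bubble is at most $C(m)\,T_*\ell^{-2/n}$. By the separation of the $y_i$, the other groups contribute at most $CT_*$. If $A$ and then $\ell$ are large, we get $q_j<\de/2$, and all the penalties vanish.

The separation also shows that the pairs of bubbles at distance less than $\eta$ contribute at most $(C\eta^2+o(1))T_*^2$ to the double sum in \eqref{Fexp}, as $\ell\to\infty$. So this sum is $T_*^2(\iint\Gamma\,d\nu\,d\nu+o(1))$, uniformly on $\mathcal D$. Since $\sum t_j^2\leq T_*^2/\ell$, we deduce from \eqref{neg} that, for large $\ell$,
$$\cF\geq\frac{\kappa\beta}4T_*^2-C\de^{1+\theta}T_*>2\sigma\qquad\text{on }\mathcal D .$$

\emph{Intersection.} Retain from $\Phi\in\mathcal H_\ell$ only the centers and the total weight of each group, and divide by $(\mathfrak S_m)^\ell$. The set $\mathcal D$ corresponds to the closed manifold $\prod_i\big(\mathcal Z(y_i,\rho)\times\{T_*/\ell\}\big)$, of codimension $(m+n)\ell$.

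By \eqref{bc}, parameters with some $\tau_i\in\{0,\de\}$ are never mapped into it. Parameters with two equal points in a group are not mapped into it either, since by equivariance their images have two equal centers. During a homotopy, its preimage is thus a compact subset of the manifold $\big((Y_m^\circ/\mathfrak S_m)\times(0,\de)\big)^\ell$, which has dimension $(m+n)\ell$. The mod $2$ intersection number is therefore defined and invariant. For $\Phi_0$ it is a product of $\ell$ factors equal to $1$. Hence every $\Phi\in\mathcal H_\ell$ meets $\mathcal D$.
\end{proof}

\subsection{Proof of Proposition \ref{crit}}
Let $\ell$ be the first integer with $\gamma_\ell>\sigma$. By \eqref{step} we have $\gamma_\ell\leq2\sigma$, so there is $\Phi\in\mathcal H_\ell$ with $\cF\circ\Phi<3\sigma$.

Suppose that the proposition is false. Then, for each $k$ and all small $\underline t$, there is no critical value in $[\sigma/2,3\sigma]$ on $X(k,\underline t)$. This also holds for $k=0$, where the only critical value is $0$. The set $\{\cF\geq\sigma/2\}$ is compact in $X(k,\underline t)$. A partition of unity and an averaging give an $\mathfrak S_k$-invariant pseudo-gradient field with values in the tangent cone. We obtain an equivariant semiflow on $\{\cF>-\infty\}\subset X(k,\underline t)$ which does not increase $\cF$, and whose time one map sends $\{\cF<3\sigma\}$ into $\{\cF<\sigma\}$.

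We modify $\Phi$ by induction on $k=0,\dots,m\ell$. Assume that $\cF\circ\Phi<3\sigma$ everywhere, and that $\cF\circ\Phi<\sigma$ wherever fewer than $k$ bubbles are active. Let $\mathcal K\subset Q_\ell$ be the set where exactly $k$ bubbles are active and $\cF\circ\Phi\geq\sigma$. It is compact, by upper semicontinuity and the induction hypothesis. Choose $\underline t$ as above, and so small that the active weights exceed $2\underline t$ on $\mathcal K$.

Near $\mathcal K$, exactly $k$ weights exceed $\underline t$. Apply the semiflow to $h$ and to these $k$ bubbles, and leave the other bubbles unchanged. Run it for a time given by an invariant cut-off function which equals $1$ on $\mathcal K$ and is supported in a small neighborhood of $\mathcal K$.

Zero weights remain zero and positive weights remain positive. The neighborhood can be chosen to avoid the parameters with some $\tau_i=\de$, where $\cF\circ\Phi=-\infty$. So the new map belongs to $\mathcal H_\ell$. By upper semicontinuity and compactness, it satisfies $\cF\circ\Phi<3\sigma$ if the neighborhood is small. Where exactly $k$ bubbles are active, $\cF\circ\Phi$ has not increased, and on $\mathcal K$ it is now less than $\sigma$. Where fewer are active, nothing has changed. This completes the induction step.

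At the end we have $\cF\circ\Phi<\sigma$ on $Q_\ell$, which contradicts $\gamma_\ell>\sigma$. \hfill$\square$

\section{Existence of solutions}\label{sec:exist}

We now prove Proposition \ref{exist}. Let $(h,z)$ be one of the critical points given by Proposition \ref{crit}. We first show that all the penalties are inactive.

\subsection{The configuration is stationary}
Increasing a weight is always an allowed direction. Hence
\begin{equation}\label{kkt}
\partial_{t_j}F\geq A\,\Xi'(AT)+\sum_{i\neq j}\Xi'(q_i)K(\xi_i,\xi_j)\geq0,
\end{equation}
and the first inequality is an equality if $t_j>\underline t$. By \eqref{dtF}, we get $q_j\leq C\de/A+C\de^{1+\theta}$. We fix $A$ so large that this is less than $\de/2$ for small $\de$, and that Lemma \ref{large} holds. The terms $\Xi(q_j)$ then vanish near $z$. So $\partial_{\xi_j}F=0$, and $z$ is stationary. Moreover, by \eqref{kkt},
\begin{equation}\label{pen}
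\frac13\sum_jt_j\partial_{t_j}F\geq\frac13AT\,\Xi'(AT)\geq\Xi(AT).
\end{equation}

\subsection{No bubble is heavy}
By \eqref{pen} and the first part of Proposition \ref{lower},
$$3\sigma\geq\cF(h,z)\geq\de^3\|h\|_{H^s}^2-C\de^N|\log\de| .$$
Since $N\geq4$, the tensor $h$ lies in the interior of $\mathcal B$ when $\de$ is small. Therefore
\begin{equation}\label{heq}
\partial_gF[h']=-2\de^3\langle h,h'\rangle_{H^s}\qquad\text{for all }h'\in H_\de .
\end{equation}
For small $\de$ we have $2\eta_0\de^3<\de^2|\log\de|^{-b}$. By Proposition \ref{stress}, no bubble is heavy.

\subsection{The total weight is small}
If $AT\geq\de/2$, then \eqref{pen} and the second part of Proposition \ref{lower} give
$$\cF(h,z)\geq c\,(\de/A)^N>3\de^{N+1}=3\sigma,$$
which is false. So $AT<\de/2$, and $\Xi'(AT)=0$. By \eqref{kkt} and Proposition \ref{reduction}(b), we conclude that
\begin{equation}\label{azero}
a_j=0\qquad\text{whenever }t_j>\underline t .
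\end{equation}

\subsection{Passing to the limit}
Let $\underline t\to0$, with $\de$ and $k$ fixed. Along a subsequence, $h$ converges in $\mathcal B$, and the centers and the weights converge. The bubbles whose weights do not tend to $0$ converge to an admissible configuration $z'$, because $q_j<\de/2$ and $AT<\de/2$.

Suppose that $z'$ is empty. By Proposition \ref{reduction}(e), both $F$ and $\partial_gF$ tend to $0$. Then $h\to0$ by \eqref{heq}, and so $\cF(h,z)\to0$. This contradicts $\cF(h,z)\geq\sigma/2$.

Thus $z'$ is not empty. By \eqref{azero} and Proposition \ref{reduction}(e), all its multipliers vanish. The corresponding function $u$ solves $P_gu=u^p$ for the limit metric $g\in\cG$, and it is smooth by elliptic regularity. At any center of $z'$,
$$u(\xi_j)\geq t_j^{-1}-C_1\de\geq\frac1{2\de}.$$
Since $\de$ is arbitrarily small, Proposition \ref{exist} is proved. \hfill$\square$

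\section{Generic metrics}\label{sec:gen}

\subsection{Proof of Proposition \ref{generic}}
Condition (i) holds on an open and dense set by \cite{GHJL}. For (ii) and (iii), we show that the bad jets of metrics at a point lie in a closed semialgebraic set of codimension greater than $n$, invariant under changes of coordinates. By Thom's transversality theorem \cite{GG}, the metrics whose jets avoid such a set form an open and dense set.

The value of $\mathcal C_g$ at a point is an affine function of the highest derivatives of $g$ on which it depends. Its linear part is a nonzero $O(n)$-equivariant map into an irreducible representation, of dimension $5$ if $n=3$ and $9$ if $n=4$. So it is surjective, and $\{\mathcal C_g=0\}$ has codimension $5$ or $9$. This gives (ii).

For a solution of \eqref{over}, we have
$$\Ric=4(n-1)\hat g+\psi^{-1}(\nabla^2\psi-c_n\,df\otimes df)^\circ .$$
In harmonic coordinates, $\Ric_{ab}=-\frac12\hat g^{cd}\partial_c\partial_d\hat g_{ab}$ plus terms of lower order. We can therefore solve the system for $\partial_n^2f$ and $\partial_n^2\psi$, and then for $\partial_n^2\hat g$. The right sides are rational functions of the other derivatives of order at most $2$, with nonvanishing denominators. By induction, the $r$-jet of $(\hat g,f,\psi)$ at a point is a rational function of its Taylor coefficients of degree at most $1$ in $x_n$. There are $O(r^{n-1})$ such coefficients.

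In any chart, the $r$-jet of $g$ is obtained from that of $\hat g$ by means of the $r$-jet of a conformal factor and the $(r+1)$-jet of a diffeomorphism. These jets of $g$ thus lie in an invariant semialgebraic set of dimension at most
$$(n+1)\frac{r^n}{n!}+O(r^{n-1}),$$
and its closure has the same dimension. The space of all $r$-jets of metrics has dimension at least $\frac{n(n+1)}2\frac{r^n}{n!}$. For large $r$ the codimension exceeds $n$, which gives (iii). \hfill$\square$

\subsection{Proof of Proposition \ref{nondeg}}
We use the normalization $Pu=u^p$. Let $\mathcal L=P-pu^{p-1}$ and $\mathcal N=\ker\mathcal L$. Among the pairs formed by a metric and a solution in a small neighborhood of $(g,u)$, choose one for which $\dim\mathcal N$ is minimal, and call it $(g,u)$ again. We assume that $\mathcal N\neq0$ and derive a contradiction.

For traceless $h$, put $\cT(v,w)[h]=\partial_g\big(\int vP_gw\,dv_g\big)[h]$. The integral is conformally covariant, and the first variation of the scalar curvature gives
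\begin{equation}\label{T}
4n(n-1)\,\cT(v,w)[h]=\int_M\big\langle h,\ \nabla^2(vw)-vw\Ric-c_n\,dv\otimes dw\big\rangle\,dv_g .
\end{equation}
Let $Z\in\mathcal N\setminus\{0\}$. By unique continuation, there is a ball on which neither $u$ nor $Z$ vanishes. On this ball we use the metric $\hat g=|u|^{N-2}g$, whose scalar curvature is $4n(n-1)$. The function $f=Z/u$ satisfies $\Delta f=4nf$.

If $\cT(u,Z)=0$, then \eqref{T}, written for $\hat g$, shows that the triple $(\hat g,0,Z/u)$ solves \eqref{over}. This is excluded by Proposition \ref{generic}(iii). So the map $h\mapsto\cT(u,\cdot)[h]$ is onto $\mathcal N^*$.

Consider a pair $(h,v)$, with $h$ traceless, which solves the linearized equation
\begin{equation}\label{lineq}
\int w\,\mathcal Lv\,dv_g+\cT(u,w)[h]=0\qquad\text{for all }w .
\end{equation}
By the surjectivity just proved and the implicit function theorem, $(h,v)$ is tangent to a smooth curve of pairs formed by a metric and a solution. By minimality and upper semicontinuity, the dimension of the kernel is constant along this curve. The derivative of the Hessian of $J$ along the curve therefore vanishes on $\mathcal N$:
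\begin{equation}\label{hess}
\cT(Z,Z)[h]=p(p-1)\int u^{p-2}Z^2v\,dv_g .
\end{equation}
Taking $h=0$ and $v\in\mathcal N$, we see that there is $Z'$ with $\mathcal LZ'=p(p-1)u^{p-2}Z^2$. By \eqref{lineq} and \eqref{hess}, the linear form $\cT(Z,Z)+\cT(u,Z')$ vanishes on every $h$ for which \eqref{lineq} is solvable. These are exactly the $h$ such that $\cT(u,\cdot)[h]=0$ on $\mathcal N$. After adding an element of $\mathcal N$ to $Z'$, we obtain
$$\cT(Z,Z)+\cT(u,Z')=0 .$$
On the ball above, set $f'=Z'/u$ and $\psi=f^2+f'$. For the metric $\hat g$ we have $\Delta f'=4nf'+4npf^2$. Together with \eqref{T}, this shows that $(\hat g,f,\psi)$ satisfies all the equations of \eqref{over}.

If $\psi$ vanished identically, we would have $(df\otimes df)^\circ=0$. Then $f$ would be constant, hence zero because $\Delta f=4nf$, which is false. So $\psi\neq0$ on a smaller ball, contradicting Proposition \ref{generic}(iii). This proves Proposition \ref{nondeg} and completes the proof of Theorem \ref{main}. \hfill$\square$

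\end{document}
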